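\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathscr D}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\ka}{\varkappa}
\newcommand{\e}{\varepsilon}
\newcommand{\z}{\zeta}
\newcommand{\Om}{\Omega}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\gf}{\mathfrak g}
\newcommand{\hm}{\mathfrak h}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The degree of ill-posedness of the cone-beam transform with incomplete data}
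\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we find the exact degree of ill-posedness of the X-ray transform with sources on a curve that violates the Kirillov--Tuy completeness condition. The object is supported in an arbitrary bounded convex domain $\Om\subset\R^d$, $d\ge2$, and the curve is piecewise algebraic. This setting includes circular cone-beam, short-scan fan-beam and limited-angle tomography. We construct a function $\gamma(x,\xi)$ with the following property, valid off an algebraic hypersurface. The coefficient of the object along a wave packet with center $x$ and frequency $\ka\xi$ is determined by data of accuracy $e^{-T\ka}$ if $T>\gamma(x,\xi)$, and cannot be found by any method if $T<\gamma(x,\xi)$. The function $\gamma$ is given by the boundary derivative of a plurisubharmonic extremal function on the set of complex hyperplanes that miss $\Ob$. For a ball scanned from a circle we compute $\gamma$ explicitly as an elliptic integral. The proofs use the Fantappi\`e transform and H\"ormander's $L^2$ estimate.
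\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Let $\Om\subset\R^d$, $d\ge2$, be a bounded open convex set, and let $S\subset\mathbb{RP}^d\setminus\Ob$ be a finite union of nondegenerate closed arcs of real algebraic curves. The points of $S$ are called \emph{sources}. For $f\in L^2(\Om)$, a source $a$ and a line $L$ through $a$, put
\begin{equation}\label{def D}
\D_af(L):=\int_Lf,\qquad \|\D f\|^2:=\int_S\|\D_af\|_{L^2}^2\,da .
\end{equation}
The measures on $S$ and on the lines through $a$ are those of the standard metric of $\mathbb{RP}^d$. The operator $\D$ is the cone-beam transform, or the fan-beam transform if $d=2$. A source at infinity produces a parallel beam, so limited-angle tomography is included.

We identify $\z=(\z_0,\z')\in\C^{1+d}$ with the affine function $\z(y)=\z_0-\z'\cdot y$, and its class in $\mathbb{CP}^d$ with the hyperplane $\{\z=0\}$. For a source in homogeneous coordinates, $\z(a)=\z_0a_0-\z'\cdot a'$. Let $\V\subset\mathbb{RP}^d$ be the set of real hyperplanes that meet $S$. A pair $(x,\xi)\in\Om\times(\R^d\setminus\{0\})$ is \emph{visible} if the hyperplane
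\[
\ell_{x,\xi}(y):=\xi\cdot(x-y)
\]
belongs to $\V$, and \emph{invisible} otherwise.

Our concern is with the invisible pairs. If all hyperplanes that meet $\Om$ cross $S$, then $\D$ has an inversion formula \cite{Tuy}. If some of them miss $S$, inversion is unstable in Sobolev norms \cite{Finch}, and microlocal analysis shows that the singularities at the invisible pairs are lost \cite{GU,Quinto}. Logarithmic stability estimates for the Radon transform with limited data were proved in \cite{CDR,AB}, and it was shown in \cite{KRS} that a logarithm cannot be avoided. These results do not give the rate at which an individual invisible singularity is attenuated. For the limited-angle problem in a disc, the singular value decomposition \cite{Davison,Louis} reduces the question to Slepian's asymptotics \cite{Slepian}. For cone-beam data, Clackdoyle and Noo \cite{CN} proposed a geometric index of incompleteness and tested it numerically.

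A rate that depends on the location is known for a one-dimensional model. The finite Hilbert transform between two multi-intervals arises when limited data are inverted line by line \cite{BKT16}. Bertola, Blackstone, Katsevich and Tovbis \cite[Section 5.4]{BBKT} analyzed its inversion to leading order for touching multi-intervals. They found that the frequency $\ka$ at the point $x$ is amplified by $\exp(\ka/|\gf_{\rm im}'(x)|)$, where $\gf$ is the $\gf$-function of their Riemann--Hilbert problem. Our goal is to find the corresponding exponent for the tomographic problem itself, in every dimension, and to prove that it is sharp from both sides.

The real part of the $\gf$-function is replaced by a plurisubharmonic (psh) function. Put
\[
\Om^*:=\{\z\in\mathbb{CP}^d:\ \z\ne0\text{ on }\Ob\},\qquad
Y:=\{\z\in\Om^*:\ \z(a)=0\text{ for some }a\in S\},
\]
and let $\omega$ be the relative extremal function of $Y$ in $\Om^*$:
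\begin{equation}\label{def omega}
\omega:=\sup\{u:\ u\text{ is psh on }\Om^*,\ u\le0,\ u\le-1\text{ on }Y\}.
\end{equation}
Since $\z(\Ob)$ is convex, every point of $\Om^*$ has a representative in the tube $\T:=\{\z\in\C^{1+d}:\Im\z>0\text{ on }\Ob\}$. We define
\begin{equation}\label{def gamma}
\gamma(x,\xi):=\liminf_{\T\ni\z\to\ell_{x,\xi}}\frac{\Im\z(x)}{|\omega(\z)|}.
\end{equation}
In the setting of \cite{BBKT} the analogue of $\omega$ is $-\frac12-\Re\gf$, and \eqref{def gamma} becomes $|\xi|/|\gf'_{\rm im}(x)|$.

Outside a finite set, which includes the endpoints, $S$ is an analytic curve. We call such points of $S$ smooth. The real hyperplanes that are tangent to $S$ or contain a non-smooth point form a semi-algebraic set of dimension less than $d$. We fix a non-constant homogeneous polynomial $Q$ that vanishes on this set and put $Z:=\{Q=0\}\subset\mathbb{CP}^d$. Finally, for $\ka\ge1$ let
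\begin{equation}\label{packet}
\phi_{x,\xi}(y):=(\ka/\pi)^{d/4}\exp\left(i\ka\,\xi\cdot(y-x)-\tfrac\ka2|y-x|^2\right),\qquad \|\phi_{x,\xi}\|=1 .
\end{equation}

\begin{theorem}[main result]\label{thm:main}
Let $x\in\Om$, $\xi\ne0$ and $\ell_{x,\xi}\notin Z$. The following assertions hold.
\begin{enumerate}
\item The function $\gamma$ is continuous at $(x,\xi)$, and $\gamma(x,\lambda\xi)=|\lambda|\gamma(x,\xi)$ for $\lambda\neq0$. It vanishes if $(x,\xi)$ is visible, and $0<\gamma(x,\xi)<\infty$ otherwise.
\item If $T>\gamma(x,\xi)$, there are $C,c>0$ such that
\begin{equation}\label{stab}
|(f,\phi_{x,\xi})|\le Ce^{-c\ka}\left(\|f\|+e^{T\ka}\|\D f\|\right),\qquad f\in L^2(\Om),\ \ka\ge1 .
\end{equation}
The same constants serve all pairs in a neighborhood of $(x,\xi)$.
\item If $0<T<\gamma(x,\xi)$, there are $C,c>0$ and functions $f_\ka\in C_0^\infty(\Om)$ such that
\begin{equation}\label{ghost}
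\|f_\ka-\phi_{x,\xi}\|\le Ce^{-c\ka},\qquad \sup_{a\in S}\|\D_af_\ka\|_{L^2}\le Ce^{-T\ka},\qquad \ka\ge1 .
\end{equation}
\end{enumerate}
\end{theorem}

Suppose that $\|f\|\le1$ and that $\D f$ is known with a small error $\e$. By statement (2), any reconstruction that respects these two bounds gives the coefficient of $f$ at the point $x$ and the frequency $\xi\ln(1/\e)$ with error $O(\e^c)$, provided that $\gamma(x,\xi)<1$. If $\gamma(x,\xi)>1$, statement (3) shows that this coefficient can have modulus close to $1$ while the data are smaller than $\e$. Thus $\{\gamma=1\}$ is the resolution limit in phase space. In spectral terms, $\gamma$ plays the role of the principal symbol of $-\ln(\D^\dagger\D)^{1/2}$.

\begin{corollary}\label{cor:main}
Let $\mathcal E(\lambda)$ be the spectral projector of $(\D^\dagger\D)^{1/2}$ for the interval $[0,\lambda]$. Let $(x,\xi)$ be as in Theorem~\ref{thm:main}, and let $\phi$ be the restriction of $\phi_{x,\xi}$ to $\Om$. Then, for some $c=c(T)>0$,
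\[
\|\mathcal E(e^{-T\ka})\phi\|=O(e^{-c\ka})\ \text{ if }T>\gamma(x,\xi),\qquad
\|\phi-\mathcal E(e^{-T\ka})\phi\|=O(e^{-c\ka})\ \text{ if }0<T<\gamma(x,\xi).
\]
\end{corollary}

The most widely used incomplete trajectory is the circle. In this case $\gamma$ can be computed.

\begin{theorem}\label{thm:circle}
Let $\Om$ be the unit ball in $\R^3$ and $S=\{y_1^2+y_2^2=R^2,\ y_3=0\}$, $R>1$. A pair $(x,\xi)$ is invisible if and only if $s_*:=|x\cdot\xi|/\sqrt{\xi_1^2+\xi_2^2}\in(R,\infty]$. Theorem~\ref{thm:main} applies to every such pair, and
\begin{equation}\label{gamma circle}
\gamma(x,\xi)=\int_R^{s_*}\left(\frac{H}{s^2-R^2}+m^2-\frac{n^2}{s^2-1}\right)_+^{1/2}\frac{ds}{\sqrt{s^2-1}},
\end{equation}
where $(\cdot)_+$ is the positive part and
\[
m=x_1\xi_2-x_2\xi_1,\quad n=|x_3|\sqrt{|\xi|^2-(x\cdot\xi)^2},\quad H=(1-|x|^2)\left((x\cdot\xi)^2-R^2(\xi_1^2+\xi_2^2)\right).
\]
In particular, for $x=(0,0,x_3)$, $x_3\ne0$, and $\xi=(0,0,\xi_3)$,
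\begin{equation}\label{axis}
\gamma(x,\xi)=|\xi_3|\,|x_3|\sqrt{1-x_3^2}\,\arcsin\frac1R .
\end{equation}
\end{theorem}

For the pairs in \eqref{axis} the index of \cite{CN} equals $|x_3|/R$. For large $R$ the exponent is therefore approximately the product of this index, the frequency, and the radius of the horizontal section of the ball.

We assume throughout that the projections are not truncated. Theorem~\ref{thm:main} says nothing about the value $T=\gamma(x,\xi)$ or the hyperplanes in $Z$. It does not cover transcendental curves such as the helix, because the polynomial $Q$ is needed in Lemma~\ref{lem:barrier}.

Several of our tools are classical. The duality between $\Om$ and $\Om^*$ is due to Martineau, see \cite{APS}. The Fantappi\`e transform was related to the Radon transform in \cite{HS}, and identity \eqref{source id} below is a complex form of the identities in \cite{HSSW,Grangeat}. Extremal psh functions were applied to support theorems for the Radon transform in \cite{BS}. Their normal derivatives along $\R^d$ were studied by Bedford and Taylor \cite{BT}, and the comparison of an envelope with its translates goes back to Walsh \cite{Walsh}.

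We proceed in the following order. In Section~\ref{sec:F} we show that $\omega$ controls the Fantappi\`e transform of every function with small data. Section~\ref{sec:omega} describes the asymptotics of $\omega$ near an invisible hyperplane. In Section~\ref{sec:proof} we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}, and in Section~\ref{sec:circle} we prove Theorem~\ref{thm:circle}. Two auxiliary Lemmas are proved in the Appendices.

\begin{remark}[Notation]
The letters $C,c$ denote positive constants that do not depend on $\ka$. Functions on $\Om$ are extended by zero, $\|\cdot\|$ is the $L^2$ norm, $\hat f(\eta)=\int f(y)e^{-iy\cdot\eta}dy$, and $B_r$ is the open ball of radius $r$ about $0\in\R^d$. We write $z^2=\sum z_j^2$ for complex vectors. A property holds \emph{near $\V$} if it holds on the intersection of $\Om^*$ with a neighborhood of $\V$ in $\mathbb{CP}^d$.
\end{remark}

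\section{The Fantappi\`e transform and the extremal function}\label{sec:F}

\subsection{The Fantappi\`e transform and the data}
Put $k:=d-1$, $c_k:=(-i)^k/(k-1)!$, and
\[
\Delta(\z):=\min_{\Ob}|\z|,\qquad \mathcal M_N(\z):=|\z|^{N-k}\Delta(\z)^{-N},\quad N\ge k .
\]
Here $|\z|$ in $\mathcal M_N$ is the norm in $\C^{1+d}$. The Fantappi\`e transform of a distribution $f$ supported in $\Ob$ is
\begin{equation}\label{def F}
\F f(\z):=\int\frac{f(y)\,dy}{\z(y)^k}.
\end{equation}
It is holomorphic and homogeneous of degree $-k$ on $\{\Delta>0\}$. By the residue theorem,
\begin{equation}\label{borel}
\hat f(z)=\frac1{2\pi c_k}\oint e^{-is}\F f(s,z)\,ds,\qquad z\in\C^d,
\end{equation}
where the contour goes clockwise around $z\cdot\Ob$. With the same $k$, this formula holds in any number of variables. The following converse is proved in Appendix~\ref{app:F}.

\begin{lemma}\label{lem:inv}
Let $G$ be holomorphic and homogeneous of degree $-k$ on $\{\Delta>0\}$, with $|G|\le C\mathcal M_N$. Then $G=\F f$ for a distribution $f$ supported in $\Ob$.
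\end{lemma}

Let $a\in S$. Choose a basis $e_0,\dots,e_k$ of the real affine functions vanishing at $a$, with $e_0>0$ on $\Ob$, and put $e=(e_1,\dots,e_k)$. The fibers of the map $e/e_0:\Ob\to\R^k$ lie on the lines through $a$. Let $g_a$ be the density of the push-forward of $e_0^{-k}f\,dy$ under this map. Since $k=d-1$, the factor $e_0^{-k}$ cancels the variation of the Jacobian along each line. Hence $g_a$ equals $\D_af$ times a smooth positive function, and
\begin{equation}\label{source id}
\F f(se_0-z\cdot e)=\int_{\R^k}\frac{g_a(u)\,du}{(s-z\cdot u)^k}.
\end{equation}
The basis can be chosen to depend continuously on $a$ locally. As $S$ is compact, all constants related to this construction are uniform in $a$. In particular,
\begin{equation}\label{small on Y}
|\F f(\z)|\le C\Delta(\z)^{-k}\|\D_af\|\qquad\text{if }\z(a)=0 .
\end{equation}

\subsection{The extremal function}
We use three standard facts, see \cite{Klimek,Ransford}.
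\begin{itemize}
\item If a psh function is bounded above by a continuous function almost everywhere, then the bound holds everywhere.
\item A non-constant path in $\C$ is not thin at its endpoint. That is, the value of a subharmonic function at the endpoint equals its upper limit along the path.
\item (Hartogs' lemma.) Let $u_j$ be psh and locally uniformly bounded above on a connected manifold. The upper regularization $u$ of $\limsup u_j$ is psh or identically $-\infty$, and $u=\limsup u_j$ almost everywhere. Moreover, $\limsup\max_Ku_j\le\max_Ku$ for compact $K$.
\end{itemize}
Note that $\Om^*$ is connected, since it is the image of $\T$.

\begin{proposition}\label{prop:omega}
\leavevmode
\begin{enumerate}
\item The function $\omega$ is psh, $-1\le\omega<0$, and $\omega=-1$ on $Y$.
\item Let $T,\e>0$ and let $K\subset\Om^*$ be compact. If $\ka$ is large enough, then every $f\in L^2(\Om)$ with $\|f\|+e^{T\ka}\|\D f\|\le1$ satisfies
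\begin{equation}\label{two const}
|\z|^k|\F f(\z)|\le\exp\left(\ka\big(T\max_K\omega+\e\big)\right),\qquad\z\in K .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Call a point of $Y$ regular if it has a simple zero along $S$ at a smooth source. We claim that a psh function $u$ which is $\le-1$ at the regular points is $\le-1$ on $Y$. If $a$ is smooth, almost every point of $\Om^*\cap\{\z(a)=0\}$ is regular, so $u\le-1$ on this set. If $\z(a)=0$ and $a$ is not smooth, take a real $b$ with $b(a)\ne0$. Consider the path $\z-b\,\z(\tilde a)/b(\tilde a)$, where $\tilde a\to a$ along an arc of smooth sources. It lies in a complex line, it tends to $\z$, and $u\le-1$ on it. Hence $u(\z)\le-1$, and the claim follows.

Near a regular point let $a(\sigma)$ be an analytic parametrization of $S$, and solve $\z(a(\sigma))=0$ for $\sigma$. The solution can be completed to holomorphic coordinates $(\sigma,w)$ in a polydisc of radius $r$ centered at that point. The set $\{\Im\sigma=0\}$ lies in $Y$. In either half of the disc $|\sigma|<r$, and for $|\sigma|<r/2$, the harmonic measure of the diameter is at least $1-C|\Im\sigma|$. Its density is at most $1/|\Im\sigma|$.

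Consequently, every $u$ in \eqref{def omega} satisfies $u\le-1+C|\Im\sigma|$, and so does the upper regularization of $\omega$. By the claim, this regularization is admissible in \eqref{def omega}. Together with the maximum principle this proves (1).

To prove (2), let $f_j$ satisfy its hypothesis with $\ka_j\to\infty$. Put $u_j=\ka_j^{-1}\ln|\F f_j|$, where $\z$ is normalized to equal $1$ at a fixed point of $\Om$. The functions $\F f_j$ are locally uniformly bounded, so the regularized upper limit $u$ of $u_j$ is $\le0$. By \eqref{small on Y},
\[
\int_{-r}^r|\F f_j(\sigma,w)|^2d\sigma\le Ce^{-2T\ka_j}\qquad\text{for each }w .
\]
Subharmonicity in the half-discs and Jensen's inequality give $\limsup u_j\le-T(1-C|\Im\sigma|)$ for $\Im\sigma\ne0$. Thus $u\le-T$ at the regular points, and therefore on $Y$. It follows that $u\le T\omega$, and Hartogs' lemma gives \eqref{two const}.
\end{proof}

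Let $\ell+iv\in\T$ with $\ell,v$ real. Then $\ell+sv\in\T$ for $\Im s>0$. If $u$ is psh and bounded above on $\Om^*$, Poisson's inequality and Fatou's lemma yield
\begin{equation}\label{poisson}
u(\ell+iv)\le\frac1\pi\int_\R\limsup_{\sigma\to0+}u\big(\ell+(s+i\sigma)v\big)\frac{ds}{1+s^2}.
\end{equation}

\begin{proposition}\label{prop:visible}
\leavevmode
\begin{enumerate}
\item If $u\le0$ is psh on $\Om^*$ and $u\le-1$ near $\V$, then $u\le\omega$.
\item For $\ell+iv\in\T$,
\begin{equation}\label{pencil}
\omega(\ell+iv)\le-\frac1\pi\int_{\{s:\ \ell+sv\in\V\setminus Z\}}\frac{ds}{1+s^2}.
\end{equation}
\item $\omega(\z)\to-1$ as $\z$ tends in $\mathbb{CP}^d$ to a point of $\V\setminus Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\ell+iv$ vanishes at a source, so does $\ell+sv$ for all real $s$. Hence \eqref{poisson} shows that the function $u$ in (1) is $\le-1$ on $Y$. This proves (1).

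For (2) it suffices, by \eqref{poisson}, to prove that $\omega(\ell+i\sigma v)\le-1+C\sigma$ when $\ell\in\V\setminus Z$ and $v>0$ on $\Ob$. The hyperplane $\ell$ crosses $S$ transversally. So for small real $s$ there is a source $a(s)$, analytic in $s$, at which $\ell+sv$ vanishes. Take $e_0$ for the source $a(0)$ as in \eqref{source id}, and a real $b$ with $b(a(0))\ne0$. For $\e>0$ put
\[
\z_s:=\ell+sv+i\e\left(e_0-\frac{e_0(a(s))}{b(a(s))}\,b\right).
\]
On a closed upper half-disc that does not depend on $\e$, the point $\z_s$ is holomorphic in $s$ and lies in $\T$. For real $s$ it lies in $Y$. Hence $\omega(\z_{i\sigma})\le-1+C\sigma$. Since a segment is not thin at its endpoint, we may let $\e\to0$.

After the substitution $s=-\tan\alpha$, the integral in \eqref{pencil} is the measure of the set
\[
\{\alpha\in(0,\pi):\ \Re(e^{i\alpha}\z)\in\V\setminus Z\},\qquad\z=\ell+iv .
\]
This measure depends only on the class of $\z$. The set $\V\setminus Z$ is open in $\mathbb{RP}^d$ by transversality, so the measure tends to $\pi$ when $\z$ tends to a point of that set. This proves (3).
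\end{proof}

\section{Asymptotics of $\omega$ near an invisible hyperplane}\label{sec:omega}

In this Section and the next we fix $(x,\xi)$ as in Theorem~\ref{thm:main} and write $\ell=\ell_{x,\xi}$, $\gamma=\gamma(x,\xi)$, $\phi=\phi_{x,\xi}$. After a rigid motion, which changes the norms in \eqref{def D} by bounded factors, we have $x=0$ and $\xi=(0,\dots,0,\tau)$ with $\tau>0$.

\subsection{Local coordinates}
Write $y=(y',y_d)$. We parametrize the hyperplanes near $\ell$ by
\[
\z_P(y):=P_0-P'\cdot y'-y_d,\qquad P=(P_0,P')=p+iq\in\C^d,
\]
and write $\omega(P)$ for $\omega(\z_P)$. Let $K_p\subset\R^{d-1}$ be the projection of the convex set $\Ob\cap\{\z_p=0\}$, and let
\[
\Lambda_p:=\{q\in\R^d:\ q_0>q'\cdot y'\text{ for all }y'\in K_p\}.
\]
Since $0\in\Om$, the set $K_0$ is a neighborhood of $0$, and
\begin{equation}\label{sections}
(1-o(1))K_0\subset K_p\subset(1+o(1))K_0,\qquad p\to0 .
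\end{equation}
For small $P$ we have $\z_P\in\Om^*$ if and only if $q\in\pm\Lambda_p$. Thus, for small $r_0$, the part of $\Om^*$ with $|P|<r_0$ is the disjoint union of the open set
\[
W:=\{P:\ |P|<r_0,\ q\in\Lambda_p\}
\]
and its complex conjugate. On $W$ we have $|q|\le Cq_0$.

\begin{lemma}\label{lem:local}
A sequence in $\Om^*$ has representatives $\z\in\T$ tending to $\ell$ if and only if it tends to $P=0$ within $W$. In this case $\Im\z(x)=(1+o(1))\tau q_0$. Consequently,
\begin{equation}\label{gamma local}
\gamma=\liminf_{W\ni P\to0}\frac{\tau q_0}{|\omega(P)|}.
\end{equation}
\end{lemma}

\begin{proof}
Let $P\to0$ and $\z=\lambda\z_P\in\T$. The affine function $\Im\z$ is positive on $\Ob$, so $|\Im\lambda|\le|\Im\z|\le C\,\Im\z(0)$. Since $\Im\z(0)=q_0\Re\lambda+p_0\Im\lambda$, we get $\Im\z(0)=(1+o(1))q_0\Re\lambda$ and $\Im\lambda=o(\Re\lambda)$. Hence $P\in W$ if and only if $\Re\lambda>0$. In that case a positive rescaling gives $\lambda\to\tau$.
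\end{proof}

\subsection{A barrier}
The boundary values of $\omega$ are discontinuous at the boundary of $\V$. The next Lemma allows us to enlarge $\V$ slightly at an arbitrarily small cost in \eqref{gamma local}.

\begin{lemma}\label{lem:barrier}
Let $\ell\notin\V\cup Z$. Then $\gamma>0$, and there is a psh function $\rho\le0$ on $\Om^*$ with the following properties.
\begin{enumerate}
\item $\rho(P)\ge-2q_0$ for all small $P\in W$.
\item For every $\e>0$ we have $\omega+\e\rho\le-1$ near $\V$.
\item Let $\e>0$. If $M$ is an affine map of $\R^d$ close enough to the identity and $M\Om\subset\Om$, then
\begin{equation}\label{translate}
\omega(\z\circ M)+\e\rho(\z)\le\omega(\z),\qquad\z\in\Om^* .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The mean value of $\ln|\z(y)|$ over $y\in\Om$ is pluriharmonic on $\{\Delta>0\}$ and differs from $\ln|\z|$ by a bounded function. Hence, for large $C$,
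\[
\rho_0(\z):=\frac{\ln|Q(\z)|}{\deg Q}-\frac1{|\Om|}\int_\Om\ln|\z(y)|\,dy-C
\]
is psh on $\Om^*$ and $\rho_0\le-1$. It tends to $-\infty$ at $Z$ and is bounded away from $Z$.

Decrease $r_0$ so that the ball $|P|\le r_0$ misses $\V\cup Z$ and $|q|^2\le q_0$ on $W$. For every $r>0$ the function
\begin{equation}\label{flat}
|q|^2-\dist(p,B_r)^2=\max_{b\in\R^d,\ |b|\le r}\Re\left(-(P-b)^2\right)
\end{equation}
is psh. So $\rho_1:=|q|^2-\dist(p,B_{r_0/4})^2-2q_0$ is psh and negative on $W$. There is $c_1>0$ such that $\rho_1\le-c_1$ at the points of $W$ with $|P|\ge3r_0/4$.

The function equal to $\max(-1,\rho_1/c_1)$ on $W$ and to $-1$ elsewhere is therefore psh on $\Om^*$. By Proposition~\ref{prop:visible}(1) it does not exceed $\omega$. Thus $|\omega(P)|\le2q_0/c_1$ for small $P\in W$, and $\gamma>0$.

Choose $c>0$ with $c\rho_0>-c_1$ on $W$. Put $\rho=\max(\rho_1,c\rho_0)$ on $W$ and $\rho=c\rho_0$ elsewhere. This function is psh and satisfies (1). We have $\e\rho\le-1$ in an open neighborhood of $\V\cap Z$. The rest of $\V$ is a compact subset of $\V\setminus Z$. In a neighborhood of this subset $\rho\le-c$ and, by Proposition~\ref{prop:visible}(3), $\omega\le-1+c\e$. This proves (2).

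If $M$ is close to the identity, then $\omega(\z\circ M)\le-1+c\e$ in a smaller neighborhood of the same compact set. So the left side of \eqref{translate} is also $\le-1$ near $\V$, and Proposition~\ref{prop:visible}(1) gives (3).
\end{proof}

\subsection{Uniformity of the boundary derivative}
The lower limit in \eqref{gamma local} bounds $|\omega|$ from below only along some sequence. We now show that such a bound holds, in a fixed direction, over a whole neighborhood of $\ell$ in $\mathbb{RP}^d$. This is the reason why statements (2) and (3) of Theorem~\ref{thm:main} have the same threshold.

\begin{proposition}\label{prop:slope}
Let $T>\gamma$. There are $v\in\Lambda_0$ and $\theta,r_1>0$ such that
\begin{equation}\label{slope}
T\omega(p+itv)\le-(\tau v_0+\theta)t,\qquad|p|\le r_1,\quad0<t\le r_1 .
\end{equation}
\end{proposition}

\begin{proof}
If $\ell\in\V\setminus Z$, this follows from Proposition~\ref{prop:visible}(3). Let $\ell\notin\V$, and suppose that the conclusion fails. Then
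\begin{equation}\label{contra}
\limsup_{p\to0,\ t\to0+}\frac{\omega(p+itv)}t\ge-\frac{\tau v_0}T\qquad\text{for every }v\in\Lambda_0 .
\end{equation}
We shall deduce that $\gamma\ge T$.

Fix $\e>0$. For small $\delta>0$ and $b\in\R^d$ put
\[
My:=(1-\delta)(y',\,y_d-b_0+b'\cdot y'),\qquad P^\delta=p^\delta+iq^\delta:=\big(P_0/(1-\delta),P'\big).
\]
Then $\z_P\circ M=(1-\delta)\z_{P^\delta+b}$. Choose $\delta$ small in terms of $\e$, and then $r$ small in terms of $\delta$. For $|b|\le2r$ we have $M\Om\subset\Om$, and Lemma~\ref{lem:barrier} gives
\begin{equation}\label{shift}
\omega(P)\ge\omega(P^\delta+b)-2\e q_0\qquad\text{for small }P\in W,\quad|b|\le2r .
\end{equation}
Let $\Lambda\subset\Lambda_0$ be the open convex set of all $q\in B_r$ such that $q_0>(1+\delta/2)q'\cdot y'$ for $y'\in K_0$. By \eqref{sections}, $q^\delta\in\Lambda$ for all small $P\in W$. If $r$ is small, we also have $\overline{B_r}+i\Lambda\subset W$.

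Put $N=16/r^2$. By \eqref{flat}, the function $\tilde\omega:=\omega+N\big(|q|^2-\dist(p,B_{r/2})^2\big)$ is psh on $W$. Define
\[
E(q):=\max_{|p|\le r}\tilde\omega(p+iq),\qquad q\in\Lambda .
\]
Since $-1\le\omega\le0$, the maximum is attained with $|p|\le3r/4$. Hence for $|b|<r/8$ we have $E(q)=\max_{|p|\le7r/8}\tilde\omega(p+b+iq)$. The right side is psh in $b+iq$ and does not depend on $b$. Therefore $E$ is convex. As $E(q)\le N|q|^2$, convexity gives $E(tq)\le tE(q)$ for $0<t<1$. Also $E(tq)\ge\omega(p+itq)$ for $|p|\le r/2$. Now \eqref{contra} implies $E(q)\ge-\tau q_0/T$, and so
\[
\max_{|p|\le r}\omega(p+iq)\ge-\frac{\tau q_0}T-N|q|^2,\qquad q\in\Lambda .
\]
We apply this to $q^\delta$ and use \eqref{shift}. For all small $P\in W$ we obtain
\[
|\omega(P)|\le\frac{\tau q_0}{(1-\delta)T}+N|q^\delta|^2+2\e q_0 .
\]
Let $P\to0$, then $\delta\to0$, and then $\e\to0$. By \eqref{gamma local} we get $\gamma\ge T$, which is a contradiction.
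\end{proof}

\section{Degree of ill-posedness of inverting $\D$}\label{sec:proof}

\subsection{The wave packet in the coordinates $P$}
We have $\hat\phi(\eta)=C\ka^{-d/4}\exp(-|\eta-\ka\xi|^2/2\ka)$. For an integer $j\ge0$, $P_0\in\C$ and small $P'\in\C^{d-1}$, put
\[
\Psi_j(P):=\int_\R\lambda^je^{i\lambda P_0}\hat\phi(\lambda P',\lambda)\,d\lambda .
\]
This is a Gaussian integral, and its evaluation gives
\begin{equation}\label{Psi}
|\Psi_j(P)|\le C\ka^{C}(1+|P_0|)^je^{\ka\Re\Theta(P)},\qquad
\Theta(P):=\frac{(\tau+iP_0)^2}{2(1+P'^2)}-\frac{\tau^2}2 .
\end{equation}
We need two properties of the phase. The first follows from Taylor's formula, and the second is a direct calculation:
\begin{align}
\Re\Theta(\pm P_0,P')&\le\mp\tau q_0-c|p|^2+C|q|^2&&\text{for small }P,\label{phase 1}\\
\Re\Theta(P_0,p')&=-\frac{q_0(2\tau-q_0)+p_0^2+\tau^2|p'|^2}{2(1+|p'|^2)}&&\text{for real }p'.\label{phase 2}
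\end{align}

\subsection{The stability estimate}
We prove statement (2) of Theorem~\ref{thm:main}. We may assume that $\ka$ is large and that $\|f\|+e^{T\ka}\|\D f\|\le1$. Put $G(P)=\F f(\z_P)$. Take $v,\theta,r_1$ from Proposition~\ref{prop:slope}, and fix a small $r\le r_1$.

Since $\hat f$ is bounded, Plancherel's formula and the substitution $\eta=\lambda(p',1)$ give
\[
(2\pi)^d(f,\phi)=\int_{|p'|<r}\int_0^\infty\lambda^k(\hat f\hat\phi)(\lambda p',\lambda)\,d\lambda\,dp'+O(e^{-c\ka}).
\]
For $\Im P_0>0$ we have $G(P_0,p')=c_k\int_0^\infty\lambda^{k-1}e^{i\lambda P_0}\hat f(\lambda p',\lambda)\,d\lambda$. By Parseval's formula, the inner integral above equals
\[
\frac1{2\pi c_k}\int_{\R+i/\ka}G(P_0,p')\Psi_1(-P_0,p')\,dP_0 .
\]
On this line $|G|\le C\ka^k$. By \eqref{Psi} and \eqref{phase 2}, the region $|p|\ge r$ contributes $O(e^{-c\ka})$. It remains to estimate the integral of the holomorphic form $G(P)\Psi_1(-P_0,P')\,dP$ over $B_r+i(\ka^{-1},0)$.

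Let $\chi\in C_0^\infty(B_r)$, $0\le\chi\le1$, with $\chi=1$ on $B_{r/2}$. For a small fixed $t>0$ we deform the contour to
\[
P=p+i(\ka^{-1},0)+it\chi(p)v,\qquad p\in B_r .
\]
There is $c>0$ such that $v_0-v'\cdot y'>0$ on $\Ob\cap\{|y_d|\le c\}$. On the rest of $\Ob$ we have $|\z_p|\ge c/2$ if $r$ is small. So $\Delta(\z_P)\ge1/\ka$ throughout the deformation. Hence Stokes' theorem applies, and $|G|\le C\ka^k$ on the new contour.

For $r/2\le|p|<r$, \eqref{phase 1} gives $\Re\Theta(-P_0,P')\le C(t+\ka^{-1})-cr^2/4$. This is bounded above by a negative constant if $t$ is small.

For $|p|\le r/2$ we use \eqref{slope}. By upper semicontinuity, the set $\overline{B_{r/2}}+itv$ has a compact neighborhood $K\subset\Om^*$ on which $T\omega\le-(\tau v_0+3\theta/4)t$. For large $\ka$ this part of the contour lies in $K$. There \eqref{two const} and \eqref{phase 1} give
\[
|G(P)|\le Ce^{-\ka(\tau v_0+\theta/2)t},\qquad\Re\Theta(-P_0,P')\le\tau v_0t+Ct^2+C/\ka .
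\]
The constant in the second inequality does not depend on $t$, so we may assume that $Ct<\theta/4$. The integrand is then $O(e^{-c\ka})$, and \eqref{stab} follows.

A nearby pair is brought to the standard position by a rigid motion close to the identity. The function $\omega$ entered only through the neighborhood $K$, and all the other inequalities persist under such a change. So the same $v,r,t,K$ can be used, and the constants are locally uniform.

\subsection{Construction of functions with small data}
We prove statement (3) of Theorem~\ref{thm:main}. Again we may assume that $\ka$ is large. Since $\gamma>0$, Proposition~\ref{prop:visible}(3) shows that $\ell\notin\V$. Fix $T<T'<\gamma$ and put
\[
u:=T'(\omega+\e\rho).
\]
Then $u\le0$ is psh, and $u\le-T'$ near $\V$. If $\e$ is small, \eqref{gamma local} and Lemma~\ref{lem:barrier}(1) give $\theta>0$ such that $u\ge-(\tau-\theta)q_0$ for small $P\in W$. By \eqref{phase 1} and the inequality $|q|\le Cq_0$, there is a small $r<r_0$ such that
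\begin{equation}\label{shell}
\Re\Theta\le u-c\qquad\text{on }W\cap\{r/2\le|P|\le r\}.
\end{equation}

\emph{Step 1: the Fantappi\`e transform.} Let $\chi(P)$ be a smooth cutoff supported in $|P|<r$ and equal to $1$ for $|P|\le r/2$. Define a smooth function $G_0$ on $\{\Delta>0\}$, homogeneous of degree $-k$, by
\[
G_0(\z_P):=c_k\chi(P)\Psi_{k-1}(P)\quad\text{for }P\in W,\qquad G_0:=0\quad\text{over }\Om^*\setminus W .
\]
Fix $y_*\in\Om$ with $\ell(y_*)\ne0$ and work in the chart $\z(y_*)=1$. In this chart $\Om^*$ is an open subset of $\C^d$. It is pseudoconvex, because its complement is a union of complex hyperplanes. The support of $G_0$ is bounded if $r$ is small. By \eqref{Psi} and \eqref{shell}, $|\bar\partial G_0|\le Ce^{\ka(u-c)}$.

We use H\"ormander's theorem \cite[Theorem 4.4.2]{Hor1}. It states that, for a psh function $\psi$ and a $\bar\partial$-closed $(0,1)$-form $\alpha$ on a pseudoconvex open set in $\C^d$, the equation $\bar\partial g=\alpha$ has a solution with $\int|g|^2e^{-\psi}(1+|z|^2)^{-2}\le\int|\alpha|^2e^{-\psi}$ whenever the last integral is finite. We obtain a smooth $G_1$ with
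\[
\bar\partial G_1=\bar\partial G_0,\qquad\int_{\Om^*}|G_1|^2e^{-2\ka u}|\z|^{-4}\le Ce^{-2c\ka}.
\]
On a ball $B\subset\C^d$ with center $\z$ and radius $\varrho$ one has
\[
|G_1(\z)|\le C\big(\varrho\sup_B|\bar\partial G_1|+\varrho^{-d}\|G_1\|_{L^2(B)}\big),
\]
see \cite[Lemma 15.1.8]{Hor2}. We take for $\varrho$ a small multiple of $\Delta(\z)$, and then extend $G_1$ by homogeneity. The function $G:=G_0-G_1$ is holomorphic. Since $G_0=0$ and $u\le-T'$ near $\V$, we get, for some $N=N(d)$,
\begin{equation}\label{G bounds}
|G_1|\le Ce^{-c\ka}\mathcal M_N\ \text{ everywhere},\qquad|G|\le Ce^{-T'\ka}\mathcal M_N\ \text{ near }\V .
\end{equation}
The neighborhood of $\V$ does not depend on $\ka$. By Lemma~\ref{lem:inv}, $G=\F f_0$ for a distribution $f_0$ supported in $\Ob$.

\emph{Step 2: comparison with the wave packet.} We compute $\hat f_0(\eta)$ for real $\eta$ from \eqref{borel}. For $|\eta|\le1$ we use a fixed large circle. On it $G_0=0$, so $\hat f_0(\eta)=O(e^{-c\ka})$, and the same bound holds for $\hat\phi(\eta)$.

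For $|\eta|\ge1$ we use the contour at distance $\tau/2$ from the segment $\eta\cdot\Ob$. The contribution of $G_1$ is $O(e^{-c\ka}|\eta|^N)$. Unless $\eta=\lambda(p',1)$ with $|p'|<r$, the contribution of $G_0$ vanishes and $\hat\phi(\eta)=O(e^{-c\ka})$. In the remaining case $|\lambda|\ge1/2$, and the substitution $s=\lambda P_0$ shows that $G_0$ contributes
\[
\frac{\lambda^{1-k}}{2\pi}\int_{\Im P_0=\tau/(2|\lambda|)}e^{-i\lambda P_0}\chi(P_0,p')\Psi_{k-1}(P_0,p')\,dP_0 .
\]
Without $\chi$ this expression equals $\hat\phi(\eta)$, by Fourier inversion. On the line of integration $0<q_0\le\tau$ and $|e^{-i\lambda P_0}|\le e^{\tau/2}$. So, by \eqref{Psi} and \eqref{phase 2}, the removal of $\chi$ costs $O(e^{-c\ka})$. With $N_1=N+d$ we conclude that
\begin{equation}\label{weak}
\|f_0-\phi\|_{H^{-N_1}}\le Ce^{-c\ka}.
\end{equation}

\emph{Step 3: smoothing.} Let $h=e^{-c_2\ka}$, where $c_2>0$ is small. For large $C_1$ the maps $M_zy=(1-C_1h)y+z$, $|z|\le h$, send $\Ob$ into $\Om$. Let $J_hg$ be the average of $g\circ M_z^{-1}$ against a standard mollifier supported in $|z|\le h$. Then
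\[
\|J_hg\|_{H^j}\le C_jh^{-j-N_1}\|g\|_{H^{-N_1}},\qquad\|J_h\phi-\phi\|\le C\ka h .
\]
Put $f_\ka:=J_hf_0\in C_0^\infty(\Om)$. For small $c_2$, \eqref{weak} gives the first inequality in \eqref{ghost}. It also gives $\|f_\ka\|_{H^j}\le C_jh^{-j-N_1}$.

\emph{Step 4: the data.} Up to a bounded factor, $\F f_\ka(\z)$ is an average of $G(\z\circ M_z)$, and $\Delta(\z\circ M_z)\ge\Delta(\z)$. So $\F f_\ka$ satisfies the second bound in \eqref{G bounds} in a smaller neighborhood of $\V$.

Let $a\in S$, and let $g_a$ correspond to $f_\ka$ as in \eqref{source id}. For $\eta\in\R^k$ with $|\eta|\ge1$ we compute $\hat g_a(\eta)$ from \eqref{borel} and \eqref{source id}. We use a contour at a small fixed distance from the real segment it encloses. On it $\z=se_0-\eta\cdot e$ satisfies $\Delta(\z)\ge c$ and is close to $\Re\z\in\V$ in $\mathbb{CP}^d$. Hence $|\hat g_a(\eta)|\le Ce^{-T'\ka}|\eta|^N$ for $|\eta|\ge1$.

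We use this bound for $|\eta|\le h^{-2}$, and the bound $\|g_a\|_{H^j}\le C_j\|f_\ka\|_{H^j}$ for $|\eta|>h^{-2}$. Since $g_a$ is supported in a fixed ball, $\|g_a\|\le C\|\hat g_a\|_{L^2(|\eta|\ge1)}$. Therefore
\[
\|\D_af_\ka\|\le Ce^{-T'\ka}h^{-2N-d}+C_jh^{j-N_1}
\]
uniformly in $a$. Taking first $c_2$ small and then $j$ large, we obtain the second inequality in \eqref{ghost}.

\subsection{Properties of $\gamma$ and the spectral projectors}
We prove statement (1) of Theorem~\ref{thm:main}. Positive homogeneity is clear from \eqref{def gamma}. Evenness holds because the map $\z\mapsto-\bar\z$ preserves $\T$ and $\omega$. For visible pairs $\gamma=0$ by Proposition~\ref{prop:visible}(3), and for invisible pairs $\gamma>0$ by Lemma~\ref{lem:barrier}. In the latter case we apply \eqref{pencil} to $\ell+itv$ and let $t\to0$. As only finitely many of the hyperplanes $\ell+sv$ lie in $Z$, we find that
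\begin{equation}\label{simple bound}
\gamma(x,\xi)\le\frac{\pi v(x)}{\operatorname{meas}\{v(a)/\ell(a):\ a\in S\}}\qquad\text{for every affine }v>0\text{ on }\Ob .
\end{equation}
The denominator is positive for generic $v$, so $\gamma<\infty$.

The ratio $\Im\z(\tilde x)/\Im\z(x)$ tends to $1$ uniformly on $\T$ as $\tilde x\to x$. Hence \eqref{def gamma} is lower semicontinuous. If $T>\gamma(x,\xi)$, then \eqref{stab} holds at all nearby pairs. It is incompatible with \eqref{ghost}, so $\gamma\le T$ at these pairs. Thus $\gamma$ is continuous, and Theorem~\ref{thm:main} is proved.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Put $\mathcal E=\mathcal E(e^{-T\ka})$. If $T>\gamma$, we apply \eqref{stab} to $f=\mathcal E\phi$, for which $(f,\phi)=\|f\|^2$ and $\|\D f\|\le e^{-T\ka}\|f\|$. If $T<\gamma$, we take $f_\ka$ from \eqref{ghost} with some $T'\in(T,\gamma)$ in place of $T$. Then $\|f_\ka-\mathcal Ef_\ka\|\le e^{T\ka}\|\D f_\ka\|\le Ce^{-(T'-T)\ka}$, and the assertion follows.
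\end{proof}

\section{The circular trajectory}\label{sec:circle}

In this Section we prove Theorem~\ref{thm:circle}. We take $Q=\z_0^2-R^2(\z_1^2+\z_2^2)$. Then $\V=\{Q\le0\}$, so no invisible plane belongs to $Z$. Denote the right side of \eqref{gamma circle} by $\gamma_0$. We bound $\omega$ from below by an explicit psh function, and from above along an explicit holomorphic curve.

\subsection{Coordinates}
Normalize the points of $\Om^*$ by $\z_0=1$. The set $\z'\cdot\Ob$ is a filled ellipse with foci $\pm\sqrt{\z'^2}$, and the squares of its semi-axes add up to $|\z'|^2$. It omits the point $1$ if and only if $1+|\z'^2-1|>|\z'|^2$. Let $w^2=\z'^2-1$ with $\Im w\ge0$. The last inequality is equivalent to
\begin{equation}\label{tube}
\Im w>|\Im\z'| .
\end{equation}
Put $\z_\pm=\z_1\pm i\z_2$, $w_\pm=\z_3\pm w$ and $t=1/(\z_+\z_-)$, so that $w_+w_-=1-1/t$. Then \eqref{tube} reads
\begin{equation}\label{tube 2}
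\Im w_+>0>\Im w_-,\qquad|\Im w_+\Im w_-|>(\Im\z_1)^2+(\Im\z_2)^2 .
\end{equation}
In particular, on $\Om^*$ we have $t\in\overline\C\setminus[0,1]$ and $\vartheta:=\arg w_+-\arg w_-\in(0,2\pi)$. We write
\begin{equation}\label{coords}
\z_\pm=t^{-1/2}e^{\pm i\varphi},\qquad w_\pm=(1-1/t)^{1/2}e^{\pm\beta},\qquad2\Im\beta=\vartheta .
\end{equation}
Real translations of $\varphi$ are rotations about the axis. Real translations of $\beta$ preserve \eqref{tube 2} and do not change $\z_1,\z_2$, so they preserve $Y$ as well. Hence $\omega$ does not depend on $\Re\varphi$ and $\Re\beta$.

The integrand in \eqref{gamma circle} is at most $C(s^2-R^2)^{-1/2}(s^2-1)^{-1/2}$, because $|m|\le|x\cdot\xi|/s$ for $s\le s_*$. So $\gamma_0$, like $\gamma$, is continuous on the set of invisible pairs, and it suffices to consider a dense subset. By homogeneity and symmetry we may assume that
\[
\xi_1^2+\xi_2^2=1,\quad x\cdot\xi=s_*>R,\quad x_3,\xi_3>0,\quad m>0,\quad\nu:=1-\frac{x_3\xi_3s_*}{s_*^2-1}\ne0 .
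\]

Let $\z\to\ell=\ell_{x,\xi}$ in $\T$. Then $w$ has a negative limit, as one checks for $\z=(s_*+i\sigma,\xi)$. On the conjugate side the limit is positive. Thus $\ell$ has real coordinates $t=s_*^2$, $\varphi$, $\beta$, with $\beta<0$. With $s=\sqrt t$, the nearby real planes are
\[
(s,\ \cos\varphi,\ \sin\varphi,\ \sqrt{s^2-1}\cosh\beta).
\]
Consider the value of this affine function at $x$. Its derivatives with respect to $\varphi,\beta,s$ at $\ell$ are $m,n,\nu$. The function $\Phi:=m\varphi+n\beta+\nu\sqrt t$ is real-analytic and homogeneous of degree $0$ near $\ell$. Since $\ell(x)=0$, its differential at $\ell$ is evaluation at $x$. As $|\Im\z|\le C\,\Im\z(x)$ on $\T$, it follows that
\begin{equation}\label{Phi}
\Im\Phi(\z)=(1+o(1))\,\Im\z(x),\qquad\T\ni\z\to\ell .
\end{equation}

\subsection{The $\gf$-function and the lower bound}
A direct calculation gives
\[
\frac{n^2}{s_*^2-1}-(s_*^2-1)\nu^2-m^2=1-x_3^2-(s_*-x_3\xi_3)^2-m^2=1-|x|^2 .
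\]
Hence the function
\[
F(t):=\frac H{t-R^2}+m^2-\frac{n^2}{t-1}=\frac{m^2(t-t_1)(t-t_2)}{(t-1)(t-R^2)}
\]
satisfies $F(s_*^2)=-(s_*^2-1)\nu^2<0$. It is positive just to the right of $R^2$ and at infinity, so $R^2<t_1<s_*^2<t_2$. Put $\A:=\overline\C\setminus([0,R^2]\cup[t_1,t_2])$ and
\[
\gf(t):=\Re\int_{t_1}^t\mathfrak k(z)\,dz,\qquad
\mathfrak k(t):=-\frac{m\sqrt{(t-t_1)(t-t_2)}}{2(t-1)\sqrt{t(t-R^2)}} .
\]
Both roots are analytic in $\A\setminus\{\infty\}$ and asymptotic to $t$ at infinity. Note that $\mathfrak k^2=F/(4t(t-1))$.

\begin{lemma}\label{lem:g}
\leavevmode
\begin{enumerate}
\item The function $\gf$ is single-valued, bounded on bounded sets, harmonic in $\A\setminus\{\infty\}$, and subharmonic in $\C\setminus[0,1]$. The sum $\gf+\frac m2\ln|t|$ is harmonic at $\infty$.
\item $\gf=-\gamma_0+\pi n/2$ on both shores of $(0,1)$, $\gf=-\gamma_0$ on $(1,R^2]$, and $\gf=0$ on $[t_1,t_2]$. Moreover, $\gf\le0$ on $(1,\infty)$.
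\item $\gf(t)=(1+o(1))|\nu\,\Im\sqrt t|$ as $t\to s_*^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\mathfrak k$ is real on $\R\cap\A$, so $\gf$ is single-valued and $\gf(\bar t)=\gf(t)$. At infinity $\mathfrak k=-m/(2t)+O(t^{-2})$. We have $\mathfrak k<0$ on $(t_2,\infty)$ and $\mathfrak k>0$ on $(R^2,t_1)$. The substitution $t=s^2$ gives $\int_{R^2}^{t_1}\mathfrak k=\gamma_0$.

On the cuts $\mathfrak k$ is imaginary, so $\gf$ is locally constant there. On the upper shores of $(1,R^2)$ and $(t_1,t_2)$ we have $\mathfrak k=-i|\mathfrak k|$. Thus $\gf$ increases away from these two intervals with normal derivative $|\mathfrak k|$, and it is subharmonic across them. Near $t=1$ in the upper half-plane, $\mathfrak k=-in/(2(t-1))+O(1)$. Hence $\gf$ is bounded there, and it increases by $\pi n/2$ in passing from the right of $1$ to the left. Finally, $|\mathfrak k(s_*^2)|=|\nu|/(2s_*)$, which gives (3).
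\end{proof}

Consider the function
\[
U:=\frac m2\ln\left|\frac{\z_+}{\z_-}\right|-\frac n2\vartheta+\gf(t)
=m\ln|\z_+|-\frac n2\vartheta+\left(\gf(t)+\frac m2\ln|t|\right).
\]
The second expression shows that $U$ is psh on $\Om^*$. The inequality $1+|w|^2>|\z'|^2$ gives $|\z_+|^2\le2+2|w_+w_-|$, and so $|\z_+/\z_-|\le4|t|+2$. By Lemma~\ref{lem:g}(1), $U$ is bounded above.

At a real plane with $0<t<\infty$ we have $|\z_+|=|\z_-|$. If $t>1$, the upper limit of $U$ there is at most $\gf(t)$. If $t<1$, the limits of $w_\pm$ are real and of opposite signs, so $\vartheta\to\pi$ and $U\to-\gamma_0$. Thus the upper limit of $U$ is $\le0$ at the real planes, and $\le-\gamma_0$ at those in $\V$, outside an algebraic hypersurface. For no source $a$ does this hypersurface contain the subspace $\{\z(a)=0\}$.

We apply \eqref{poisson} at the points off this hypersurface, first in $\Om^*$ and then within each subspace $\{\z(a)=0\}$. These points have full measure, so $U\le0$ on $\Om^*$ and $U\le-\gamma_0$ on $Y$. Hence $U\le\gamma_0\omega$. As $\z\to\ell$ in $\T$, Lemma~\ref{lem:g}(3) and \eqref{Phi} give
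\[
U=-\Im\Phi+\nu\,\Im\sqrt t+\gf(t)\ge-(1+o(1))\,\Im\z(x).
\]
Therefore $\gamma\ge\gamma_0$.

\subsection{The upper bound}
Let $\mu(t)=\ln|t|+O(1)$ be the Green function of $\A$ with pole at $\infty$. Let $\theta(t)/\pi$ and $\hm(t)$ be the harmonic measures in $\A$ of $[0,1]$ and $[0,R^2]$, respectively. By Lemma~\ref{lem:g},
\begin{equation}\label{harm id}
\frac m2\mu-\frac n2\theta+\gf=-\gamma_0\hm,
\end{equation}
because both sides are bounded harmonic functions in $\A$ with the same boundary values. The next Lemma is proved in Appendix~\ref{app:curve}.

\begin{lemma}\label{lem:curve}
Let $t\in\A$ and $0<\delta<1$. Every point \eqref{coords} with
\begin{equation}\label{curve}
-2\Im\varphi=\mu(t),\qquad2\Im\beta=(1-\delta)\theta(t)+\delta\pi
\end{equation}
belongs to $\Om^*$, and $\omega\le-\hm(t)$ at this point.
\end{lemma}

Take $t=s_*^2-i\sigma\operatorname{sgn}\nu$ and $\delta=\sigma^2$, where $\sigma\to0+$. Give $\Re\varphi$ and $\Re\beta$ their values at $\ell$. The resulting points tend to $\ell$, and $w$ has a negative limit along them. By Lemma~\ref{lem:local} they have representatives $\z\in\T$ tending to $\ell$. By Lemma~\ref{lem:g}(3) and \eqref{harm id},
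\[
\Im\Phi(\z)=-\frac m2\mu+\frac n2\theta-\gf+o(\sigma)=\gamma_0\hm(t)+o(\sigma).
\]
Hopf's lemma gives $\hm(t)\ge c\sigma$, and Lemma~\ref{lem:curve} gives $|\omega(\z)|\ge\hm(t)$. So \eqref{Phi} and \eqref{def gamma} yield $\gamma\le\gamma_0$. This proves \eqref{gamma circle}.

For the pairs in \eqref{axis} we have $m=0$, $H=n^2$ and $s_*=\infty$. The substitution $s=R/\sin\alpha$ gives
\[
\gamma=n\int_R^\infty\frac{\sqrt{R^2-1}\,ds}{(s^2-1)\sqrt{s^2-R^2}}
=n\int_0^{\pi/2}\frac{\sqrt{R^2-1}\,\sin\alpha\,d\alpha}{R^2-\sin^2\alpha}=n\arcsin\frac1R .
\]
Theorem~\ref{thm:circle} is proved.

\appendix

\section{Inversion of the Fantappi\`e transform}\label{app:F}

\begin{proof}[Proof of Lemma~\ref{lem:inv}]
We follow the classical argument with the Borel transform. Define an entire function $g(z)$ by the right side of \eqref{borel}, with $G$ in place of $\F f$. On the contour at distance $1$ from $z\cdot\Ob$ we have $\Delta=1$. Hence
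\[
|g(z)|\le C(1+|z|)^N\exp\big(\max_{y\in\Ob}y\cdot\Im z\big).
\]
By the Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{Hor2}, $g=\hat f$ for a distribution $f$ supported in $\Ob$.

For $|s|>C|z|$ write $(G-\F f)(s,z)=\sum_js^{-k-j}A_j(z)$, where $A_j$ is a homogeneous polynomial of degree $j$. The integral \eqref{borel} of this series vanishes. On the other hand, it is the sum of the $A_j(z)$ with nonzero coefficients. So all $A_j$ vanish, and $G=\F f$ because $\Om^*$ is connected.
\end{proof}

\section{The extremal curve}\label{app:curve}

\begin{proof}[Proof of Lemma~\ref{lem:curve}]
Neither \eqref{tube 2} nor $\omega$ depends on $\Re\varphi$ and $\Re\beta$. So we may choose $\varphi$ and $\beta$ in \eqref{curve} to be multivalued holomorphic functions of $t$. Then $\z_\pm$ and $w_\pm$ are holomorphic on the universal cover of $\A$. This includes the points over $t=\infty$, where $\z_+$ is finite and $\z_-=0$.

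First let $\delta=0$. The function $\alpha(t):=\arg(1-1/t)$ is harmonic in $\A$. Its boundary values are $\pm\pi$ on the shores of $(0,1)$ and $0$ elsewhere. Hence $|\alpha|<\theta<\pi$. This gives $\Im w_+>0>\Im w_-$, and so $\Im w>0$. Put $z:=\z'/(w+i)$. Then
\[
|z^2|=\left|\frac{w-i}{w+i}\right|<1,\qquad|z_1\pm iz_2|\le|\z_\pm|\le C(1+|t|^{-1/2}).
\]
It follows that $|z|\le C(1+|t|^{-1/2})$.

Identify the universal cover with the unit disc. The function $1/t$ omits the ray $[1,\infty)$, so it belongs to the Hardy space $H^p$ for $p<1/2$. Hence $z\in H^p$ for $p<1$. The boundary values of $\z'$ and $w$ are real almost everywhere. So the boundary values of $z$ lie in the closed Lie ball
\[
\{z\in\C^3:\ 2|z|^2\le1+|z^2|^2\le2\}.
\]
This set is the unit ball of a norm, see \cite[Section 2]{BS}, and so it is compact and convex. By Smirnov's theorem \cite[Theorem 2.11]{Duren}, an $H^p$ function with bounded boundary values is bounded. Thus $z$ is the Poisson integral of its boundary values, and it takes all its values in the Lie ball. This means that $|\z'|^2\le1+|w|^2$, which is \eqref{tube 2} with $\ge$ in the last inequality.

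For general $\delta$ we have
\[
|\Im w_+\Im w_-|=\tfrac12|1-1/t|\,\big(\cos\alpha-\cos(2\Im\beta)\big).
\]
This quantity increases strictly with $\delta$, while $\z_1,\z_2$ do not change. So \eqref{tube 2} holds for $0<\delta<1$.

For such $\delta$, the restriction of $\omega$ to the curve is a single-valued subharmonic function of $t\in\A$ with values in $[-1,0]$. When $t$ tends to a point of $(0,1)$, a local branch of the curve tends to a real plane in $\V\setminus Z$. Then $\omega\to-1$ by Proposition~\ref{prop:visible}(3). When $t$ tends to a point of $(1,R^2)$, the limit has real $\z_1,\z_2$ with $\z_1^2+\z_2^2>R^{-2}$, and $\arg w_\pm=\pm\delta\pi/2$. It therefore lies in $Y$, and the upper limit of $\omega$ is at most $-1$. The maximum principle, with finitely many exceptional boundary points, gives $\omega\le-\hm(t)$.
\end{proof}

\end{document}
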